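# Quantum invariants determine modular categories, and property F characterizes weakly group-theoretical categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Reshetikhin–Turaev invariants of closed 3-manifolds determine a unitary modular category up to equivalence, and determine an arbitrary modular category up to an explicit sign twist. We also prove that a braided fusion category has finite braid group images if and only if it is weakly group-theoretical. Both results follow from a Nullstellensatz for commutative algebras in braided fusion categories.

## 1. Introduction

All categories are over $\mathbb C$. Müger [Mü] and Bruguières [Br] showed how to pass from a braided category to a modular one, and hence to invariants of 3-manifolds. We ask how much of the category these invariants, and the braid group representations behind them, remember.

### 1.1 Completeness of quantum invariants

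Let $\mathcal C$ be a modular category with dimensions $d_X$ and twists $\theta_X$, and put $\Delta_\pm=\sum_X d_X^2\theta_X^{\pm1}$. For a framed link $L$, let $\langle L\rangle$ be its invariant with every component colored by $\sum_X d_XX$. If surgery on $L$ gives $M$, the Reshetikhin–Turaev invariant is
$$\tau_{\mathcal C}(M)=\langle L\rangle\,\Delta_+^{-b_+}\Delta_-^{-b_-},$$
where $b_\pm$ count the positive and negative eigenvalues of the linking matrix.

One modification of a category is invisible to $\tau$. Give $\mathrm{sVec}$ the trivial twist, so that its odd line $\Pi$ has dimension $-1$. For a $\mathbb Z/2$-grading $\epsilon$ of $\mathcal D$, the *sign twist* $\mathcal D^\epsilon\subset\mathcal D\boxtimes\mathrm{sVec}$ is the ribbon subcategory with simple objects $Y\boxtimes\Pi^{\epsilon(Y)}$.

**Theorem A.** *Let $\mathcal C,\mathcal D$ be modular categories.*

1. *We have $\tau_{\mathcal C}(M)=\tau_{\mathcal D}(M)$ for all closed connected oriented 3-manifolds $M$ if and only if $\mathcal C$ is ribbon equivalent to a sign twist of $\mathcal D$. If both categories have positive dimensions, for example if they are unitary, this means that $\mathcal C$ and $\mathcal D$ are ribbon equivalent.*
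2. *Every bijection of simple objects that preserves the invariants of all colored framed oriented links in $S^3$ is induced by a ribbon equivalence.*

**Corollary B.**

1. *Two spherical fusion categories with positive dimensions have the same Turaev–Viro invariants if and only if they are Morita equivalent.*
2. *Consider unitary braided fusion categories whose degenerate objects have trivial twist. Two of them have the same invariants $\tau(M)|\Delta_+|^{-b_1(M)}$ if and only if their modular closures are equivalent.*

It was known that the whole extended field theory determines the category [BDSV, Li]. That theory contains the category as its value on the circle. For numerical invariants, Mignard and Schauenburg [MS] showed that the modular data do not suffice. Their examples were later separated by particular links and higher genus data [BDGRTW, KMS, WW]. Recently Luo and Tian [LT] showed that all links with at most two components still do not suffice. To my knowledge, no general completeness theorem was known for link invariants or for 3-manifold invariants.

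### 1.2 Property F

A braided fusion category has *property F* if the braid group $\mathrm{Br}_n$ has finite image in $\mathrm{Aut}(X^{\otimes n})$ for all $n$ and all simple $X$. Naidu and Rowell [NR] conjectured that this holds exactly when the category is *weakly integral*, that is, has integer Frobenius–Perron dimension.

A fusion category is *weakly group-theoretical* if it is Morita equivalent to one built from $\mathrm{Vec}$ by successive group-graded extensions [ENO]. Such categories are weakly integral. Green and Nikshych [GN] proved that the braided ones have property F. Conversely, property F is known to imply weak integrality under a positivity condition that includes the pseudo-unitary case [LR1], and for nondegenerate pivotal categories [ABCPT].

Let $\mathrm{Br}_n^+$ be the subgroup of braids of even length.

**Theorem C.** *A braided fusion category has property F if and only if it is weakly group-theoretical.*

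*If it is not weakly group-theoretical, there are a simple object $X$ and a number $\lambda>1$ with the following property. For infinitely many $n$, the action of $\mathrm{Br}_n^+$ on $X^{\otimes n}$ has an irreducible constituent $\rho$ of dimension at least $\lambda^n$ on which the Zariski closure of the image contains $SL(\rho)$, $SO(\rho)$ or $Sp(\rho)$.*

The second statement is a general counterpart of the density theorem of Freedman, Larsen and Wang [FLW] for Jones representations.

**Corollary D.**

1. *Every braided fusion category with property F is weakly integral.*
2. *The Naidu–Rowell conjecture is equivalent to the statement that every weakly integral fusion category is weakly group-theoretical, a question posed in [ENO]. In particular, it implies Kaplansky's sixth conjecture.*

I do not prove that weak integrality implies property F.

### 1.3 Method

Étale algebras produce invariant vectors in quantum representations; see for example [AF]. We prove converses. The braid coinvariants of the tensor powers of an object form a commutative algebra, analogous to the ring of components of Hurwitz spaces in [EVW]. We show that the points of this algebra are étale algebras.

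For symmetric categories, related commutative algebra is developed in [Ve, Co]. Our comparison of factorial with exponential growth goes back to Deligne and was used for braided categories in [EP]. Our treatment of étale algebras in Deligne products follows ideas of [DNO].

## 2. Conventions and cited results

We use [EGNO] for basic facts. We write $c$ for the braiding, $\mathcal A'$ for the centralizer of $\mathcal A$, and $\mathcal C^{\rm rev}$ for $\mathcal C$ with the reverse braiding. An algebra is commutative if its multiplication $\mu$ satisfies $\mu c=\mu$. An *étale algebra* always means a commutative separable algebra $B$ with $\mathrm{Hom}(\mathbf 1,B)=\mathbb C$. Its only ideals are $0$ and $B$.

**(E1)** An algebra in a fusion category with no nonzero nilpotent ideal is separable ([CSZ, main theorem] and [DMNO, Prop. 2.7]).

**(E2)** A braided fusion category has finitely many étale algebras up to isomorphism. This follows from Ocneanu rigidity [EGNO, §9.1], since each is the internal End of a simple object in one of finitely many indecomposable module categories.

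**(E3)** [DMNO, §3] If $B$ is étale in $\mathcal C$, its modules form a fusion category $\mathcal C_B$, and $F(X)=X\otimes B$ is a dominant tensor functor. There are natural half-braidings $\sigma_{X,N}:F(X)\otimes N\to N\otimes F(X)$ with $\sigma_{X,F(Y)}=F(c_{X,Y})$. A module is *local* if its action is invariant under the double braiding. Local modules form a fusion subcategory, and $F(X)$ is local if and only if $X$ centralizes $B$. Forgetting the module structure multiplies Frobenius–Perron dimensions by $\mathrm{FPdim}\,B$.

**(W)** [ENO, Prop. 4.1] Weakly group-theoretical categories are closed under graded extensions, equivariantizations, Deligne products and dominant images.

**(G)** [Go, Thm. 1.1] In a braided fusion category, the representations of the pure braid group $\mathrm{PBr}_n$ on the spaces $\mathrm{Hom}(Z,X_1\otimes\dots\otimes X_n)$ are semisimple.

For unitary categories, and for representations with finite image, (G) is elementary. So [Go] is needed only for the non-unitary cases of Theorem A and of the second statement of Theorem C.

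**(GT)** [GT, Thm. 1.4] Let $\dim V>6$, and let $\mathbb G$ be $GL(V)$, $O(V)$ or $Sp(V)$. Let $G\subset\mathbb G$ be a closed subgroup with reductive identity component. If $G$ and $\mathbb G$ have the same invariants in $V^{\otimes4}\otimes V^{*\otimes4}$, then $G\supset[\mathbb G,\mathbb G]$.

This theorem uses the classification of finite simple groups. We need it only for Theorem C.

We also use the following isomorphism of $\mathrm{PBr}_n$-modules, which is one of $\mathrm{Br}_n$-modules when all $Y_i$ are equal:
$$\mathrm{Hom}_{\mathcal D}(Z,Y_1\otimes\dots\otimes Y_n)^*\cong\mathrm{Hom}_{\mathcal D^{\rm rev}}(Z^*,Y_1^*\otimes\dots\otimes Y_n^*).\tag{1}$$
To obtain it, apply the duality functor, use $(c_{X,Y})^*=c_{X^*,Y^*}$, and restore the order of the factors with the half-twist braid.

For a fusion subcategory $\mathcal A$, let $B\cap\mathcal A$ be the largest subobject of $B$ lying in $\mathcal A$.

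**Lemma 2.1.** *Let $B$ be étale, with free module functor $F$.*

1. *$B\cap\mathcal A$ is étale. If it equals $\mathbf 1$, then $F$ is fully faithful on $\mathcal A$.*
2. *If $B$ lies in a subcategory equivalent to $\mathrm{sVec}$, then $B=\mathbf 1$.*
3. *Suppose that $\mathcal A_1,\mathcal A_2$ centralize each other, and that $F$ is fully faithful on both, with the same image. Then the resulting tensor equivalence $\mathcal A_1\to\mathcal A_2$ reverses the braiding.*

*Proof.* (1) The pairing $B\otimes B\to B\to\mathbf 1$ is nondegenerate, because its radical is a proper ideal. It remains nondegenerate on $B\cap\mathcal A$. Hence every nonzero ideal of $B\cap\mathcal A$ contains $\mathbf 1$, and (E1) applies. The second claim follows from $\mathrm{Hom}_B(F(Y),F(Z))=\mathrm{Hom}(Z^*\otimes Y,B)$.

(2) The odd part generates a nilpotent ideal.

(3) Let $Y_i\in\mathcal A_1$ and $Z_i\in\mathcal A_2$, and identify $F(Y_i)$ with $F(Z_i)$. Naturality of $\sigma$ in its second variable gives
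$$F(c_{Y_1,Y_2})=F(c_{Y_1,Z_2})=F(c_{Z_2,Y_1})^{-1}=F(c_{Z_2,Z_1})^{-1}.\qquad\blacksquare$$

## 3. A Nullstellensatz

Fix a braided fusion category. Let $S$ be a commutative algebra in its ind-completion whose underlying object is a countable direct sum of simple objects. Products of subobjects of $S$ commute, and one-sided ideals are two-sided. A *point* of $S$ is a surjective homomorphism from $S$ onto an étale algebra.

**Theorem 3.1.** *A finite length subobject $Q\subset S$ that is killed by every point is nilpotent.*

*Proof.* Suppose that $Q^N\ne0$ for all $N$. Each $Q^N$ has finite length, so by Zorn's lemma some ideal is maximal among those containing no $Q^N$. Replace $S$ by the quotient. Now every $Q^N$ is nonzero, and every nonzero ideal contains some $Q^N$. In particular, a product of two nonzero ideals is nonzero. It suffices to show that this $S$ is étale.

Call a right $S$-module *torsion* if each of its finite length subobjects is annihilated by a power of $Q$. Torsion modules form a Serre subcategory, stable under the functors $X\otimes-$. These functors therefore induce exact functors on the quotient category $\mathcal Q$.

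The module $S$ has no nonzero torsion submodule, since such an ideal would contain some $Q^N$. Every proper quotient of $S$ is torsion. Hence $S$ is simple in $\mathcal Q$, and
$$\mathrm{End}_{\mathcal Q}(S)=\varinjlim_N\mathrm{Hom}_S(Q^NS,S)$$
is a division algebra. Each term embeds in $\mathrm{Hom}(Q^N,S)$, so this division algebra has countable dimension. It is therefore $\mathbb C$.

Let $X$ be simple, and let $f_1,\dots,f_m:X\to S$ be linearly independent. The induced module maps $X\otimes S\to S$ remain independent in $\mathcal Q$, because $S$ has no torsion. Since $S$ is simple in $\mathcal Q$ with endomorphism algebra $\mathbb C$, the combined map $X\otimes S\to S^{\oplus m}$ is an epimorphism in $\mathcal Q$. Iterating gives an epimorphism
$$X^{\otimes m}\otimes S\longrightarrow S^{\oplus m^m}$$
whose components are the products $f_{i_1}\cdots f_{i_m}$. These products are thus linearly independent in $\mathrm{Hom}(X^{\otimes m},S)$.

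By commutativity, each of the $m!$ products with distinct indices is $f_1\cdots f_m$ precomposed with a braid. Hence
$$m!\le\dim\mathrm{End}(X^{\otimes m})\le(\mathrm{FPdim}\,X)^{2m}.$$
This bounds $m$, so $S$ has finite length. It is separable by (E1). Finally, $\mathrm{Hom}(\mathbf 1,S)$ is a finite-dimensional domain, so it is $\mathbb C$. $\blacksquare$

For an object $W$, the braid coinvariants
$$\mathrm{Sym}(W)=\bigoplus_{n\ge0}(W^{\otimes n})_{\mathrm{Br}_n}$$
form the free commutative algebra on $W$. Its points are the pairs $(B,a)$ where $B$ is étale and $a:W\to B$ generates $B$. We write $a^n:W^{\otimes n}\to B$ for the $n$-fold product.

**Corollary 3.2.** *Let $S=\mathrm{Sym}(W)$ and $R=\mathrm{Hom}(\mathbf 1,S)$.*

1. *$R$ is a finitely generated commutative $\mathbb C$-algebra, and every ideal of $S$ is generated by a finite length subobject.*
2. *If $J\subset S$ is an ideal and $\mathfrak a=\mathrm{Hom}(\mathbf 1,J)$, then $J^e\subset\mathfrak aS$ for some $e$.*
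3. *Every maximal ideal of $R$ is $\mathrm{Hom}(\mathbf 1,\mathfrak m)$ for the kernel $\mathfrak m$ of some point.*

*Proof.* For $J$ as in (2), the object $J/\mathfrak aS$ contains no copy of $\mathbf 1$. Its image under any point of $S/\mathfrak aS$ is therefore a proper ideal, hence zero. By Theorem 3.1, every finite length subobject of $J$ has a power in $\mathfrak aS$.

Apply this to $W\subset S_{>0}$. We get $W^e\subset(r_1,\dots,r_k)S$ for some homogeneous $r_i\in R$ of positive degree. By induction on degree, $S_{<e}$ generates $S$ as a module over $\mathbb C[r_1,\dots,r_k]$. So each $\mathrm{Hom}(X,S)$ is a finite module over this Noetherian ring. This proves (1), and (2) follows.

For (3), let $\mathfrak p$ be maximal and apply Theorem 3.1 to $\mathbf 1\subset S/\mathfrak pS$. $\blacksquare$

The next lemma lets us exclude points that contain a given étale algebra.

**Lemma 3.3.** *Let $A$ be étale, and suppose that $X$ does not centralize $A$. There are $r\ge1$ and a nonzero subobject $K\subset X^{\otimes r}$ with the following property. If $B$ is an étale algebra containing $A$, if $Z$ centralizes $A$ and $X$, and if $a:X\otimes Z\to B$ is any morphism, then $a^r$ vanishes on $K\otimes Z^{\otimes r}\subset(X\otimes Z)^{\otimes r}$.*

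*Proof.* Work with $A$-modules. Let $p:F(X)\to L$ be the projection onto the largest local submodule. By (E3), $L\ne F(X)$. So for large $r$ the underlying object of $L^{\otimes_Ar}$ has smaller Frobenius–Perron dimension than $X^{\otimes r}$. The restriction of $p^{\otimes r}$ to $X^{\otimes r}$ then has a nonzero kernel $K$.

The $A$-modules $B$ and $F(Z)$ are local, hence so is $B\otimes_AF(Z)^*$. By adjunction, the module map $F(X)\otimes_AF(Z)\to B$ extending $a$ factors through $p\otimes\mathrm{id}$. The multiplication of $B$ factors through $B\otimes_AB$. Moving the factors $F(Z)$ to the right with their half-braidings, we see that $a^r$ factors through $p^{\otimes r}\otimes\mathrm{id}$. $\blacksquare$

## 4. Proof of Theorem A

**Proposition 4.1.** *Let $\mathcal C,\mathcal D$ be nondegenerate braided fusion categories with $\mathrm{FPdim}\,\mathcal C\ge\mathrm{FPdim}\,\mathcal D$, and let $\sim$ be a relation between their simple objects. Suppose that, for all simple $X_1,\dots,X_n$ in $\mathcal C$, every irreducible $\mathrm{PBr}_n$-constituent of $X_1\otimes\dots\otimes X_n$ occurs in some $Y_1\otimes\dots\otimes Y_n$ with $X_i\sim Y_i$.*

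*Then there are a grading $\epsilon$ and a braided equivalence $\mathcal C\to\mathcal D^\epsilon$ that sends each simple $X$ to $Y\boxtimes\Pi^{\epsilon(Y)}$ for some $Y$ with $X\sim Y$.*

*Proof.* In $\mathcal C\boxtimes\mathcal D^{\rm rev}$ put
$$Z_X=\bigoplus_{Y:\,X\sim Y}Y^*,\qquad W=\bigoplus_XX\boxtimes Z_X,\qquad T_n=(W^{\otimes n})_{\mathrm{PBr}_n}.$$
For a subobject $K\subset X_1\otimes\dots\otimes X_n$, write
$$\widetilde K=K\boxtimes(Z_{X_1}\otimes\dots\otimes Z_{X_n})\subset W^{\otimes n}.$$

*Step 1: if $K\neq0$, then $\widetilde K$ has nonzero image in $T_n$.*

Choose a simple $Z$ and a nonzero $v\in\mathrm{Hom}(Z,K)$. By the hypothesis and (G), some intertwiner
$$\mathrm{Hom}(Z,X_1\otimes\dots\otimes X_n)\to\mathrm{Hom}(Z',Y_1\otimes\dots\otimes Y_n),\qquad X_i\sim Y_i,$$
does not kill $v$. By (1), it gives a $\mathrm{PBr}_n$-invariant functional on $\mathrm{Hom}(Z\boxtimes Z'^*,W^{\otimes n})$ that is nonzero on $\mathrm{Hom}(Z\boxtimes Z'^*,\widetilde K)$.

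*Step 2: passage to a commutative algebra.*

The symmetric group $\mathfrak S_n$ acts on $T_n$. Choose $s$ with $s!>\dim\mathrm{End}(W^{\otimes s})$. Then $\mathbb C[\mathfrak S_s]$ does not act faithfully on $T_s$, so some Young diagram $\nu$ of size $s$ does not occur in $T_s$.

For $n\ge s$, the object $T_n$ is an $\mathfrak S_s$-equivariant quotient of $T_s\otimes W^{\otimes(n-s)}$. By the branching rule, no diagram occurring in any $T_n$ contains $\nu$. So none contains the $s\times s$ square. By the hook theorem [BR], the Schur functor of such a diagram is nonzero on the super vector space $E=\mathbb C^{s|s}$.

Let $S=\mathrm{Sym}(W\boxtimes E)$, an algebra in the ind-completion of $\mathcal C\boxtimes\mathcal D^{\rm rev}\boxtimes\mathrm{sVec}$. Its degree $n$ part is $(T_n\boxtimes E^{\otimes n})_{\mathfrak S_n}$. For a nonzero subobject $P\subset T_n$, the image of $P\boxtimes E^{\otimes n}$ in $S$ is
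$$\big((\mathfrak S_nP)\boxtimes E^{\otimes n}\big)_{\mathfrak S_n}\neq0.$$
By Step 1, the image $Q_K$ of $\widetilde K\boxtimes E^{\otimes n}$ in $S$ is nonzero for every nonzero $K$. Since $Q_K^N=Q_{K^{\otimes N}}$, it is not nilpotent.

*Step 3: choice of a point.*

Put $\mathcal C^s=\mathcal C\boxtimes\mathrm{sVec}$. The centralizer of $\mathcal C$ in $\mathcal C^s$ is $\mathrm{sVec}$. By Lemma 2.1(2), each étale algebra $A\ne\mathbf 1$ in $\mathcal C^s$ fails to centralize some simple $X_A\in\mathcal C$. Let $K_A$ be the subobject given by Lemma 3.3, and put
$$K=\bigotimes_{A\neq\mathbf 1}K_A\ \otimes\bigotimes_{X\in\mathrm{Irr}\,\mathcal C}X.$$
The first product is finite by (E2). By Theorem 3.1, some point $(B,a)$ of $S$ does not kill $Q_K$.

The factors $K_A$ force $B\cap\mathcal C^s=\mathbf 1$. The remaining factors force $a$ to be nonzero on every $X\boxtimes Z_X\boxtimes E$. So for each simple $X$ there are $Y$ with $X\sim Y$ and $e\in\{0,1\}$ such that
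$$\mathrm{Hom}_B\big(F(X),F(Y\boxtimes\Pi^e)\big)\ne0.\tag{2}$$

*Step 4: the equivalence.*

By Lemma 2.1(1), $F$ is fully faithful on $\mathcal C^s$. Let $\mathcal G$ be the fusion category generated by $F(\mathcal D^{\rm rev}\boxtimes\mathrm{sVec})$. By (2), it contains $F(\mathcal C^s)$. Thus
$$2\,\mathrm{FPdim}\,\mathcal C\le\mathrm{FPdim}\,\mathcal G\le2\,\mathrm{FPdim}\,\mathcal D,$$
and both inequalities are equalities. A fully faithful or dominant tensor functor between fusion categories of equal dimension is an equivalence [EGNO, §6.3]. So $F$ identifies both $\mathcal C^s$ and $\mathcal D^{\rm rev}\boxtimes\mathrm{sVec}$ with $\mathcal G$.

These two categories centralize each other. By Lemma 2.1(3), we get a braided equivalence $\Phi:\mathcal C^s\to\mathcal D\boxtimes\mathrm{sVec}$. It fixes $\Pi$ and sends $X$ to the object $Y\boxtimes\Pi^e$ of (2). For each simple $Y$, exactly one of $Y$ and $Y\boxtimes\Pi$ therefore lies in the fusion subcategory $\Phi(\mathcal C)$. This defines a grading $\epsilon$ with $\Phi(\mathcal C)=\mathcal D^\epsilon$. $\blacksquare$

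**Proof of Theorem A(1).** Under a sign twist, each link component with an odd color acquires two signs, one from the link invariant and one from the weight $d_Y$. So $\langle L\rangle$ and $\tau$ are unchanged.

Conversely, suppose that $\tau_{\mathcal C}=\tau_{\mathcal D}$. Being a sign twist is a symmetric relation, so we may assume $\mathrm{FPdim}\,\mathcal C\ge\mathrm{FPdim}\,\mathcal D$.

We have $\tau(S^1\times S^2)=\dim\mathcal C=\Delta_+\Delta_-$. The twists are roots of unity. If $p>0$ is divisible by their orders in both categories, surgery on the $p$-framed unknot has invariant $\Delta_-$. So the two categories have the same $\Delta_\pm$. Choose a common square root $\delta$ of their global dimension.

Let $\Sigma_n$ be the double of a disk with $n$ holes. Its state space in the Reshetikhin–Turaev theory is
$$\bigoplus_{X_1,\dots,X_n,Z}\mathrm{Hom}(Z,X_1\otimes\dots\otimes X_n)\otimes\mathrm{Hom}(X_1\otimes\dots\otimes X_n,Z).\tag{3}$$
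The framed pure braid group $\mathrm{PBr}_n\times\mathbb Z^n$ is the mapping class group of the disk with holes. It acts on the first tensor factors of (3), with $\mathbb Z^n$ acting by the twists $\theta_{X_i}$.

Extend such a mapping class $\beta$ by the identity to $\Sigma_n$, and let $M_\beta$ be its mapping torus. By the trace formula of the field theory [Tu, Chs. III–V], the trace of $\beta$ on (3) is
$$\delta^{\,u}\Delta_-^{\,w}\,\tau(M_\beta),$$
where the integers $u,w$ depend only on $\beta$.

Hence the representations (3) for $\mathcal C$ and $\mathcal D$ have the same character, and so the same irreducible constituents. Proposition 4.1 applies, with $X\sim Y$ meaning $\theta_X=\theta_Y$. The resulting braided equivalence $\mathcal C\to\mathcal D^\epsilon$ preserves twists, so it is a ribbon equivalence. If $\mathcal C$ and $\mathcal D$ both have positive dimensions, $\epsilon$ must be trivial. $\blacksquare$

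**Proof of Theorem A(2).** By symmetry we may again assume $\mathrm{FPdim}\,\mathcal C\ge\mathrm{FPdim}\,\mathcal D$. Unknots and Hopf links show that the bijection preserves dimensions, twists and the $S$-matrix $(s_{TZ})$.

Color the closure of a pure braid $\beta$ by $X_1,\dots,X_n$, and color its axis by $T$. This link has invariant
$$\sum_Zs_{TZ}\,\mathrm{tr}\big(\beta\mid\mathrm{Hom}(Z,X_1\otimes\dots\otimes X_n)\big).$$
The $S$-matrix is invertible, so the bijection preserves all these traces. Apply Proposition 4.1 to the graph of the bijection. The resulting equivalence preserves twists, hence dimensions. The bijection also preserves dimensions, and these are nonzero. So $\epsilon$ is trivial. $\blacksquare$

**Proof of Corollary B.** (1) By [TV], the Turaev–Viro invariant of $\mathcal A$ is $(\dim\mathcal A)^{-1-b_1(M)}\tau_{Z(\mathcal A)}(M)$. Its value on $S^3$ determines $\dim\mathcal A$. Now apply Theorem A. A positive spherical structure is unique, and fusion categories are Morita equivalent exactly when their centers are braided equivalent [ENO, Thm. 3.1].

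(2) The functor to the modular closure sends $\sum d_XX$ to a positive multiple of the corresponding element [Br]. So the stated invariant does not change on passing to the closure. For a unitary modular category its value on $S^1\times S^2$ is $|\Delta_+|$, so it determines $\tau$. Apply Theorem A. $\blacksquare$

## 5. Proof of Theorem C

### 5.1 Reduction to minimal categories

Call a braided fusion category $\mathcal C$ *minimal* if it is not pointed, $\mathcal C'$ is $\mathrm{Vec}$ or $\mathrm{sVec}$, and every proper fusion subcategory lies in $\mathcal C'$.

**Lemma 5.1.** *Suppose that $\mathcal C$ is not weakly group-theoretical. Then a minimal category can be reached from $\mathcal C$ by repeatedly taking fusion subcategories and dominant braided images.*

*Proof.* Let $\mathcal E=\mathrm{Rep}\,G\subset\mathcal C$ be Tannakian. Müger's crossed product $\mathcal E'\rtimes\mathcal E$ is a dominant braided image of $\mathcal E'$, and $\mathcal C$ is an equivariantization of a graded extension of it [DGNO, §4.4]. By (W), it is not weakly group-theoretical.

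Passing to this category with $G\ne1$, or to a proper subcategory, lowers $\mathrm{FPdim}$ by at least 1. So we may assume that $\mathcal C$ has no nontrivial Tannakian subcategory, and that all its proper fusion subcategories are weakly group-theoretical. In particular, every symmetric fusion subcategory is $\mathrm{Vec}$ or $\mathrm{sVec}$.

By (W), $\mathcal C$ is not pointed and has no nontrivial grading. Double braiding with an invertible object defines a grading, so all invertible objects lie in $\mathcal C'$.

Let $\mathcal D$ be a fusion subcategory. The symmetric category $\mathcal D\cap\mathcal D'$ is pointed, so it equals $\mathcal D\cap\mathcal C'$. The dimension formulas of [DGNO, §3] give
$$\mathrm{FPdim}(\mathcal D\vee\mathcal D')=\frac{\mathrm{FPdim}\,\mathcal D\cdot\mathrm{FPdim}\,\mathcal D'}{\mathrm{FPdim}(\mathcal D\cap\mathcal D')}=\frac{\mathrm{FPdim}\,\mathcal C\cdot\mathrm{FPdim}(\mathcal D\cap\mathcal C')}{\mathrm{FPdim}(\mathcal D\cap\mathcal D')}=\mathrm{FPdim}\,\mathcal C.$$
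Thus $\mathcal C$ is a dominant image of $\mathcal D\boxtimes\mathcal D'$. By (W), either $\mathcal D=\mathcal C$ or $\mathcal D'=\mathcal C$. $\blacksquare$

Suppose that a braided tensor functor sends $X$ to an object containing $Y$. Every element of $\mathbb C[\mathrm{Br}_n]$ that vanishes on $X^{\otimes n}$ then vanishes on $Y^{\otimes n}$. So property F descends along the steps of Lemma 5.1, and irreducible constituents lift back along them.

In view of [GN], it remains to prove the second statement of Theorem C for a minimal category $\mathcal C$. Such a category has the following properties.

**(M1)** Its invertible objects are exactly the simple objects of $\mathcal C'$, since the pointed part is a proper subcategory.

**(M2)** If $f\ne\mathbf 1$ is invertible, then $f\otimes Y\not\cong Y$ for every simple $Y$ ([Mü, §5.3] and [ENO, Prop. 2.6]). Equivalently, $\mathbf 1$ is the only invertible summand of $Y\otimes Y^*$.

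**(M3)** If $Y$ is simple and not invertible, then $Y\otimes Y^*$ generates $\mathcal C$. Indeed, by (M2) it does not lie in $\mathcal C'$.

### 5.2 Points and perfect matchings

Fix a non-invertible simple $X\in\mathcal C$, and put $d=\mathrm{FPdim}\,X>1$. Fix $k\ge1$ and put $m=2k$. Let
$$(\mathcal C_j,X_j)=\begin{cases}(\mathcal C,X)&1\le j\le k,\\(\mathcal C^{\rm rev},X^*)&k<j\le m.\end{cases}$$
In $\mathcal C_1\boxtimes\dots\boxtimes\mathcal C_m$ put
$$W=X_1\boxtimes\dots\boxtimes X_m,\qquad S=\mathrm{Sym}(W),\qquad R=\mathrm{Hom}(\mathbf 1,S).$$
With $V_j=\mathrm{Hom}(\mathbf 1,X_j^{\otimes n})$, the degree $n$ part of $R$ is
$$R_n=(V_1\otimes\dots\otimes V_m)_{\mathrm{Br}_n}.$$
A point $(B,a)$ gives an invariant functional $\varphi_a(v)=a^n\circ v\in\mathrm{Hom}(\mathbf 1,B)=\mathbb C$ on $V_1\otimes\dots\otimes V_m$. Call the point *good* if $a\ne0$ and $B\cap\mathcal C_j=\mathbf 1$ for all $j$.

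**Lemma 5.2.** *Let $(B,a)$ be good.*

1. *The largest local submodule of $F(W)$ is isomorphic to $B$. In particular, $\mathrm{Hom}(W,B)=\mathbb Ca$.*
2. *There is a partition of $\{1,\dots,m\}$ into pairs $\{i,i'\}$ such that, for even $n$, the functional $\varphi_a$ is a product of $\mathrm{Br}_n^+$-invariant pairings $V_i\otimes V_{i'}\to\mathbb C$.*

*Proof.* By Lemma 2.1(1), each $\mathcal F_j=F(\mathcal C_j)$ is a copy of $\mathcal C_j$. These subcategories generate the category $\mathcal F$ of $B$-modules, and their objects commute up to isomorphism. Choose a minimal set $I$ such that the $\mathcal F_i$ with $i\in I$ generate $\mathcal F$.

We claim that every product $\bigotimes_{i\in I}N_i$ of simple objects $N_i\in\mathcal F_i$ is simple. By induction on the number of factors, it suffices to treat $N\otimes N'$, where $N\in\mathcal F_i$ is simple and $N'$ is simple in the subcategory $\mathcal G$ generated by the $\mathcal F_l$ with $l\in I\setminus\{i\}$. We have
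$$\mathrm{End}(N\otimes N')\cong\mathrm{Hom}(N^*\otimes N,\ N'\otimes N'^*).$$
A common simple summand of the two objects on the right lies in $\mathcal F_i\cap\mathcal G$. This is a proper subcategory of $\mathcal F_i$, so the summand is invertible. By (M2) it is the unit, which proves the claim.

Every simple object of $\mathcal F$ is therefore such a product. Multiplying the product by its dual and using (M3), we obtain:

$(*)$ If a fusion subcategory contains $\bigotimes_{l\in I}N_l$ and $N_i$ is not invertible, then it contains $\mathcal F_i$.

Apply $(*)$ to $F(X_j)\in\mathcal F_j$. Each $\mathcal F_j$ contains some $\mathcal F_i$ with $i\in I$, and equals it by dimension. Group the indices $j$ into classes according to $\mathcal F_j$. The set $I$ contains one index from each class. No class has three elements, since Lemma 2.1(3) would then make the braiding of $\mathcal C$ equal to its reverse.

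Write $F(W)=\bigotimes_{i\in I}P_i$, where $P_i\in\mathcal F_i$ is the product of the $F(X_j)$ over the class of $i$. Since $a\ne0$, the module $F(W)$ contains the unit. By the claim, each $P_i$ has an invertible summand. So no class is a singleton, and every class is a pair $\{i,i'\}$.

By (M2), $P_i=F(X_i)\otimes F(X_{i'})$ has exactly one invertible summand $F(g_i)$, with multiplicity one. Here $g_i\in\mathcal C_i$ is degenerate and $g_i\otimes g_i\cong\mathbf 1$. Hence $F(W)$ has exactly one invertible summand, namely $\bigotimes_iF(g_i)\cong B$.

Suppose that a non-invertible simple summand of $F(W)$ were local. By $(*)$, some $\mathcal F_i$ would consist of local modules. Then $\mathcal C_i$ would centralize $B$, hence $W$, hence $X_i$. This contradicts (M1), and (1) follows.

For (2), choose nonzero morphisms
$$a_i:g_i\otimes X_i\otimes X_{i'}\to B,\qquad a_0:\bigotimes_{i\in I}g_i\to B.$$
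Their product is nonzero, since it corresponds to a tensor product of epimorphisms onto the unit of $\mathcal F$. By (1) it is a multiple of $a$. By commutativity, $a^n$ is the product of $a_0^n$ and the $a_i^n$, up to a scalar and a reordering of tensor factors. Every crossing in this reordering is between objects that centralize each other.

For even $n$, fix isomorphisms $e_i:\mathbf 1\to g_i^{\otimes n}$. Then
$$\varphi_a(v_1\otimes\dots\otimes v_m)=\mathrm{const}\cdot\prod_{i\in I}a_i^n\circ(e_i\otimes v_i\otimes v_{i'}),$$
where each factor lies in $\mathrm{Hom}(\mathbf 1,B)=\mathbb C$. The map $a_i^n$ is braid invariant, and all braid generators act on $g_i^{\otimes n}$ by the same sign. So each factor is $\mathrm{Br}_n^+$-invariant. $\blacksquare$

By (E2) and Lemma 5.2(1), there are finitely many good points up to isomorphism and rescaling of $a$.

### 5.3 Good points account for the invariants

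**Proposition 5.3.** *There are subrepresentations $U_j\subset V_j$, of codimension $o(d^n)$ as $n\to\infty$, with the following property. On $U_1\otimes\dots\otimes U_m$, every $\mathrm{Br}_n$-invariant functional on $V_1\otimes\dots\otimes V_m$ agrees with a linear combination of the functionals $\varphi_a$ of good points.*

*Proof. Step 1: equations for the other points.*

The object $X_j$ generates $\mathcal C_j$. By Lemma 2.1(2), it centralizes no étale algebra $A\ne\mathbf 1$ of $\mathcal C_j$. Tensor together $X_j$ and the subobjects given by Lemma 3.3 for all these $A$. The result is a nonzero subobject $K_j\subset X_j^{\otimes r_j}$.

Let $J_j\subset S$ be the ideal generated by the image of the subobject of $W^{\otimes r_j}$ that has $K_j$ in the $j$th factor and $X_l^{\otimes r_j}$ in the others. Put $\mathfrak a_j=\mathrm{Hom}(\mathbf 1,J_j)$. Every point that is not good kills some $J_j$.

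*Step 2: the local ring at a good point.*

Let $(B,a)$ be good, with kernel $\mathfrak m$, and put $\mathfrak p=\mathrm{Hom}(\mathbf 1,\mathfrak m)$. Since $B$ is separable, its Hochschild 2-cocycles are coboundaries. So the square-zero extension $S/\mathfrak m^2\to B$ splits:
$$S/\mathfrak m^2=B\oplus\mathfrak m/\mathfrak m^2.$$
The $B$-module $\mathfrak m/\mathfrak m^2$ is generated by the image of $W$ under the second projection. It is local, because $S$ is commutative. By Lemma 5.2(1) it is a quotient of $B$.

Thus $\mathfrak m=yS+\mathfrak m^2$ for some $y\in\mathfrak p$. It follows that $\mathfrak m=yS+\mathfrak m^s$ for every $s$. By Corollary 3.2(2), $\mathfrak m^s\subset\mathfrak p^2S$ for large $s$. Applying $\mathrm{Hom}(\mathbf 1,-)$ gives $\mathfrak p=yR+\mathfrak p^2$. So the Noetherian local ring $R_{\mathfrak p}$ has a principal maximal ideal.

Define a ring homomorphism $\psi_a:R\to\mathbb C[t]$ by $\psi_a(x)=\varphi_a(x)t^n$ for $x\in R_n$. Since $a\neq0$, the ideal $S_{>0}$ maps onto $B$, so the image of $\psi_a$ contains a nonconstant polynomial. Hence $\ker\psi_a$ is a prime ideal strictly contained in $\mathfrak p$. Therefore $R_{\mathfrak p}$ is a discrete valuation ring, and
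$$\ker\psi_a\subset\ker(R\to R_{\mathfrak p}).\tag{4}$$

*Step 3: primary decomposition.*

Let $\mathfrak i$ be the intersection of the ideals $\ker\psi_a$ over all good points. Write the zero ideal of $R$ as a finite intersection of primary ideals $\mathfrak q$.

If $\sqrt{\mathfrak q}$ contains some $\mathfrak a_j$, then $\mathfrak q$ contains a power of $\mathfrak a_j$. Otherwise $\sqrt{\mathfrak q}$ does not contain $\prod_j\mathfrak a_j$. Since $R$ is finitely generated, some maximal ideal $\mathfrak p\supset\sqrt{\mathfrak q}$ then contains no $\mathfrak a_j$. By Corollary 3.2(3) and Step 1, $\mathfrak p$ comes from a good point. By (4), $\mathfrak q\supset\ker(R\to R_{\mathfrak p})\supset\mathfrak i$.

Hence $\mathfrak i\cap\bigcap_j\mathfrak a_j^N=0$ for large $N$. By Corollary 3.2(2), after increasing $N$ we have
$$\mathfrak i\cap\bigcap_j\mathrm{Hom}(\mathbf 1,J_j^N)=0.\tag{5}$$

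*Step 4: the subspaces.*

Let $U_j$ consist of those $v\in V_j$ for which every pure tensor with $j$th factor $v$ maps into $J_j^N$. This is a subrepresentation.

Write $X_j^{\otimes r_j}=K_j\oplus L_j$, and expand $X_j^{\otimes n}$ in consecutive blocks of length $r_j$. Every vector that factors through the terms with at least $N$ blocks $K_j$ lies in $U_j$. Since $\mathrm{FPdim}\,L_j<d^{r_j}$ and $N$ is fixed, the remaining terms have total Frobenius–Perron dimension $o(d^n)$. This bounds the codimension of $U_j$.

By (5), an element of $U_1\otimes\dots\otimes U_m$ that is killed by the $\varphi_a$ of all good points is zero in $R_n$. It is then killed by every invariant functional. The proposition follows by linear algebra. $\blacksquare$

### 5.4 Conclusion

Put $V=\mathrm{Hom}(\mathbf 1,X^{\otimes n})$. By (1), $V_j=V$ for $j\le k$ and $V_j=V^*$ for $j>k$. These representations are semisimple by (G). By the Perron–Frobenius theorem, there is $\kappa>0$ such that $\dim V\ge\kappa d^n$ for all large multiples $n$ of a suitable even integer. We consider only such $n$.

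Apply Proposition 5.3 with $k=1$ and with $k=4$, and intersect the resulting subspaces. This gives subrepresentations $U\subset V$ and $U'\subset V^*$, of codimension $o(d^n)$, that work for both values of $k$.

For an irreducible $\pi$, let $u_\pi$ be its multiplicity in $U$, and let $u'_\pi$ be the multiplicity of $\pi^*$ in $U'$. Invariant functionals extend from subrepresentations, by semisimplicity. So the case $k=1$ bounds $\sum_\pi u_\pi u'_\pi$ independently of $n$. On the other hand,
$$\sum_\pi\min(u_\pi,u'_\pi)\dim\pi\ \ge\ \dim U+\dim U'-\dim V=(1-o(1))\dim V.$$
Hence there is an irreducible $\pi\subset U$ with $\pi^*\subset U'$ and $\dim\pi\ge\kappa'd^n$, where $\kappa'>0$ does not depend on $n$.

If $\pi$ remains irreducible under $\mathrm{Br}_n^+$, put $\rho=\pi$ and $\Gamma=\mathrm{Br}_n$. Otherwise $\pi=\rho\oplus\beta\rho$, where $\rho$ is irreducible under $\mathrm{Br}_n^+$ and $\beta$ is an odd braid. In that case put $\Gamma=\mathrm{Br}_n^+$.

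In both cases, every $\Gamma$-invariant functional on $\rho^{\otimes4}\otimes\rho^{*\otimes4}$ extends to a $\mathrm{Br}_n$-invariant functional on $V^{\otimes4}\otimes V^{*\otimes4}$. In the second case one extends it by zero and adds its translate by $\beta$. By Proposition 5.3 and Lemma 5.2(2), every such functional is a linear combination of products of $\mathrm{Br}_n^+$-invariant pairings between the eight factors.

If $\rho$ has no nonzero $\mathrm{Br}_n^+$-invariant bilinear form, let $\mathbb G=GL(\rho)$. Otherwise such a form $b$ is nondegenerate, unique up to scalar, and symmetric or alternating. Let $\mathbb G$ be its isometry group. By Schur's lemma, all the pairings above are $\mathbb G$-invariant.

It may happen that $\Gamma=\mathrm{Br}_n$ and odd braids send $b$ to $-b$. In that case multiply the action of each braid generator by $\sqrt{-1}$. This changes neither the action on $\rho^{\otimes4}\otimes\rho^{*\otimes4}$ nor the identity component of the Zariski closure.

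The closure $G$ of the image of $\Gamma$ now lies in $\mathbb G$. It acts irreducibly, so it is reductive, and it has the same invariants as $\mathbb G$ in $\rho^{\otimes4}\otimes\rho^{*\otimes4}$. For large $n$ we have $\dim\rho\ge\kappa'd^n/2>6$, so (GT) gives $G\supset[\mathbb G,\mathbb G]$.

The group $[\mathbb G,\mathbb G]$ is $SL(\rho)$, $SO(\rho)$ or $Sp(\rho)$. It is connected, so it also lies in the closure of the image of $\mathrm{Br}_n^+$. In particular that image is infinite. This proves Theorem C, with any $\lambda$ satisfying $1<\lambda<d$. $\blacksquare$

**Proof of Corollary D.** Part (1) holds because weakly group-theoretical categories are weakly integral.

For (2), assume the Naidu–Rowell conjecture, and let $\mathcal A$ be a weakly integral fusion category. Its center is weakly integral, so it has property F. By Theorem C the center is weakly group-theoretical, and by (W) so is its dominant image $\mathcal A$. The converse follows from (1) and [GN].

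Kaplansky's sixth conjecture says that the dimension of a simple module over a complex semisimple Hopf algebra $H$ divides $\dim H$. The category $\mathrm{Rep}\,H$ is weakly integral, and the conjecture holds whenever $\mathrm{Rep}\,H$ is weakly group-theoretical [ENO, Thm. 1.5]. $\blacksquare$
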